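\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ind}{ind}

\begin{document}

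\title[Regularity after linear syzygies]{How large can regularity be after linear syzygies?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ideal has property $N_p$ if it is generated by quadrics and its minimal free resolution is linear for $p$ steps. Constantinescu, Kahle, and Varbaro asked whether the regularity of ideals with property $N_2$ can grow as fast as the number $n$ of variables. We show that it can grow doubly exponentially. Over any field and for any $p$, there are prime ideals with property $N_p$ whose next syzygies reach degree $2^{2^{n^c}}$, where $c>0$ does not depend on $n$. We also construct ideals that are generated in a fixed degree, are linear for $p$ steps, and have regularity of the largest possible order, $2^{2^{\Theta(n)}}$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A celebrated construction of Mayr and Meyer \cite{mm} shows, as Bayer and Stillman explained \cite{bs}, that equations of small degree can have syzygies of enormous degree. It accounts for the worst-case behavior of Castelnuovo--Mumford regularity, and it raises the problem of finding hypotheses that exclude this behavior.

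To state the result, let $S$ be a standard graded polynomial ring in $n$ variables over a field $\kk$. For a finitely generated graded $S$-module $M$, put
\[t_i(M) := \sup\{j \mid \Tor_i^S(M,\kk)_j \ne 0\} \quad\text{and}\quad \reg(M) := \max_i\,(t_i(M)-i).\]
Thus $t_1(S/I)$ is the largest degree of a minimal generator of $I$, and $t_2(S/I)$ is the largest degree of a minimal relation among the generators.

\begin{theorem}[\cite{cs}; \cite{mm,bs,koh}]
\label{thm:classical}
There is a constant $c>0$ such that the following hold for all large $n$.
\begin{enumerate}
\item[(a)] If $I\subset S$ is generated in degrees at most $d$, then $\reg(S/I) \le (2d)^{2^{n-2}}$.
\item[(b)] Some ideal $I\subset S$ generated by quadrics has $t_2(S/I) \ge 2^{2^{cn}}$.
\end{enumerate}
\end{theorem}

In part (b), the large degree appears at the first opportunity. One might therefore hope that an ideal whose resolution starts well must have moderate regularity, and there are results in this direction. McCullough bounded $\reg(S/I)$ by a polynomial in the numbers $t_i(S/I)$ with $i \le \lceil n/2\rceil$ \cite{mcc}. Dao, Huneke, and Schweig showed that quadratic monomial ideals with linear first syzygies have regularity $O(\log n)$ \cite{dhs}.

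In the other direction, Ullery showed that a jump in degree can occur arbitrarily late in a resolution \cite{ull}, although for quadratic ideals her construction uses many variables. There are also Koszul algebras whose resolutions are linear for $p$ steps and whose regularity has order $n^{1/p}$ \cite[Section~6]{aci}. After reviewing these examples, Constantinescu, Kahle, and Varbaro left open whether some family of quadratic ideals $I_n$ in $n$ variables, with linear first syzygies, satisfies $\lim \reg(S/I_n)/n>0$ \cite[Question~1.1]{ckv}. Theorem~\ref{mainthm} answers this question. It shows that no fixed number of linear steps prevents doubly exponential growth, even for prime ideals.

\subsection*{Notation}
We fix an arbitrary field $\kk$ and an integer $p\ge 1$. A \textbf{constant} is a positive number that depends only on $\kk$ and $p$. Ideals are homogeneous, complexes are indexed homologically, and $\NN$ contains $0$. The number of negative eigenvalues of a real symmetric matrix or quadratic form $Q$, counted with multiplicity, is denoted by $\ind(Q)$.

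\begin{definition}
An ideal $I \subset S$ has \textbf{property $N_{d,p}$} if $\Tor_i^S(S/I,\kk)$ is concentrated in degree $d+i-1$ for $1\le i\le p$. Following Green and Lazarsfeld \cite{gl}, property $N_{2,p}$ is called \textbf{property $N_p$}.
\end{definition}

Our main result is as follows.

\begin{theorem}
\label{mainthm}
There is a constant $c$ such that, for all large $n$, the polynomial ring $S$ in $n$ variables contains a prime ideal $I$ with property $N_p$ and
\[t_{p+1}(S/I) \ge 2^{2^{n^c}}.\]
\end{theorem}

Since $\reg(S/I)\ge t_{p+1}(S/I)-p-1$, the case $p=2$ answers the question above. If we allow generators of a larger fixed degree and do not ask for primality, then we reach the order of growth in Theorem~\ref{thm:classical}(a).

\begin{theorem}
\label{thm:sharp}
There are constants $c$ and $d$ such that, for all large $n$, the polynomial ring $S$ in $n$ variables contains an ideal $I$ with property $N_{d,p}$ and
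\[t_{p+1}(S/I) \ge 2^{2^{cn}}.\]
\end{theorem}

The proofs do not use the Mayr--Meyer ideals. The large degrees come instead from sums of unit fractions, which enter through Mumford's index theorem for line bundles on abelian varieties. The next example shows this in its simplest form.

\begin{example}
\label{ex:sylvester}
Let $E$ be an elliptic curve. For positive integers $\tau_1,\dots,\tau_r$, the quadratic form
\[\tau_1x_1^2+\cdots+\tau_rx_r^2-(x_1+\cdots+x_r)^2\]
defines a line bundle on $E^r$, as in Lemma~\ref{lem:index} below. Its only nonzero cohomology group is $H^1$ when $\sum 1/\tau_i>1$, and is $H^0$ when $\sum 1/\tau_i<1$. For $\tau=(2,3,7,43,\tau_5)$, the first case occurs for $\tau_5\le 1805$ and the second for $\tau_5\ge 1807$. These thresholds continue along Sylvester's sequence \cite{syl}, which grows doubly exponentially. For the $p$-fold external tensor power of the line bundle, the cohomology moves from $H^p$ to $H^0$ at the same threshold, with nothing in between.
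\end{example}

A gap of this kind in the homology of a complex is what delays the large syzygy. The form in Example~\ref{ex:sylvester} involves all $r$ coordinates in one square, however, and we need both the degrees of the equations and the number of variables to be small. We therefore replace that square by a chain of squares with three coordinates each.

\begin{remark}
Products of elliptic curves were used by Cutkosky, Ein, and Lazarsfeld to study the asymptotic regularity of powers of ideal sheaves \cite{cel}. The use of the K\"unneth formula to confine cohomology to prescribed degrees is familiar from the pure resolutions of Eisenbud and Schreyer \cite{es}. Our passage to prime ideals is the construction of McCullough and Peeva \cite{mp}, and our passage to quadrics rests on a vanishing theorem of Green \cite{green}. These last two steps increase the number of variables polynomially. We do not know whether $n^c$ can be replaced by $cn$ in Theorem~\ref{mainthm}.
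\end{remark}

\subsection*{Outline}
Section~\ref{sec:fractions} introduces the chain of quadratic forms and finds a doubly exponential threshold for it. Section~\ref{sec:strands} builds a multigraded complex whose strands have homology prescribed by these forms. In Section~\ref{sec:delay}, we take tensor powers of the strands and prove Theorem~\ref{thm:sharp}. Section~\ref{sec:primes} passes to prime ideals generated by quadrics and ends with the proof of Theorem~\ref{mainthm}.

\section{Unit Fractions and Tridiagonal Matrices}
\label{sec:fractions}

This section contains the arithmetic part of the construction. Fix $r \ge 2$, and set
\[w := \frac{1}{501}, \qquad b_1 := 100, \qquad b_2=\cdots=b_r := 502.\]
All that matters about these numbers is their parity and the inequalities used in Proposition~\ref{prop:greedy}.

Let $\tau=(\tau_1,\dots,\tau_r)$ be a tuple of positive odd integers. Let $G(\tau)$ be the symmetric tridiagonal $r\times r$ matrix with entries
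\[G(\tau)_{i,i} = \frac1{\tau_i}+5w-\frac1{b_i}, \qquad G(\tau)_{i,i+1} = -2w.\]
For $\sigma\subset\{1,\dots,r\}$, write $G_\sigma(\tau)$ for the principal submatrix indexed by $\sigma$.

Now take $2r+1$ coordinates $x_1,\dots,x_r,y_0,\dots,y_r$. Put $J_i := \{x_i,y_i,y_{i-1}\}$ and $J_\sigma := \bigcup_{i\in\sigma}J_i$. Each coordinate belongs to at most two of the triples $J_i$. Define a quadratic form in the coordinates $J_\sigma$ by
\[q_\sigma(\tau) := \sum_{i\in\sigma}\tau_ix_i^2+501\sum_{y_j\in J_\sigma}y_j^2-\sum_{i\in\sigma}b_i(x_i+y_i-2y_{i-1})^2.\]

\begin{lemma}
\label{lem:inertia}
The form $q_\sigma(\tau)$ and the matrix $G_\sigma(\tau)$ are nondegenerate, and
\[\ind q_\sigma(\tau)+\ind G_\sigma(\tau)=|\sigma|.\]
\end{lemma}

\begin{proof}
The matrix of $q_\sigma(\tau)$ is $Q=D-M^{\mathsf T}\Delta M$. Here $D$ is diagonal with entries $\tau_i$ and $501$, the matrix $\Delta$ is diagonal with entries $b_i$, and the rows of $M$ are the linear forms $x_i+y_i-2y_{i-1}$ for $i\in\sigma$. Since $Q$ is congruent to the identity modulo $2$, it is nonsingular. Also $G_\sigma(\tau)=MD^{-1}M^{\mathsf T}-\Delta^{-1}$. Taking Schur complements in the two possible ways shows that
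\[\begin{bmatrix} D & M^{\mathsf T}\\ M & \Delta^{-1}\end{bmatrix}\]
is equivalent, as a real quadratic form, to both $Q\oplus\Delta^{-1}$ and $D\oplus(-G_\sigma(\tau))$. As $D$ and $\Delta$ are positive definite, $G_\sigma(\tau)$ is nonsingular and $\ind(Q)=\ind(-G_\sigma(\tau))$.
\end{proof}

Increasing any $\tau_i$ makes $G(\tau)$ less positive. The next proposition says that positivity can be lost very late. Its proof is a version of the greedy algorithm for unit fractions.

\begin{proposition}
\label{prop:greedy}
There is a tuple $\tau$ of positive odd integers with $\tau_r>60\cdot 2^{2^r}$ such that $\ind G(\tau)=1$, while $G(\tau_1,\dots,\tau_{r-1},\tau_r-2)$ is positive definite.
\end{proposition}

\begin{proof}
Put $g := 5w-1/502$, so that $4w<g<5w$. The pivots of Gaussian elimination on $G(\tau)$ are
\[f_1=\frac1{\tau_1}+5w-\frac1{100}, \qquad f_i=\frac1{\tau_i}+g-\frac{4w^2}{f_{i-1}} \quad (i\ge2),\]
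and $\ind G(\tau)$ is the number of negative pivots. Define $\phi_r:=0$ and $\phi_{i-1}:=4w^2/(g-\phi_i)$. By descending induction,
\[4w/5<\phi_i<2w \qquad\text{for } 1\le i<r.\]
We will choose each $\tau_i$ so that $f_i$ lies just below $\phi_i$.

Put $\delta_i:=\phi_i-f_i$ and $\eta_i:=\delta_i+1/\tau_i$. Then
\[\eta_1=\phi_1+\frac{w}{100}, \qquad \eta_{i+1}=\frac{4w^2}{f_i}-\frac{4w^2}{\phi_i}=\frac{4w^2\delta_i}{\phi_if_i}.\]
In particular, $\eta_i$ depends only on $\tau_1,\dots,\tau_{i-1}$. We arrange inductively that
\begin{equation}
\label{eq:eta}
0<60\,\eta_i\le 2^{-2^i}.
\end{equation}
This holds for $i=1$, because $0<\eta_1<2.01\,w<1/240$.

Assume \eqref{eq:eta} holds for $i$, and let $\tau_i$ be the least positive odd integer with $1/\tau_i<\eta_i$. Then $\tau_i>240$ and $\eta_i\le 1/(\tau_i-2)$, so
\[0<\delta_i\le\frac{2}{\tau_i(\tau_i-2)}<6\eta_i^2\le\frac{1}{9600}<\frac{3w}{10}.\]
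If $i<r$, it follows that $f_i=\phi_i-\delta_i>w/2$. Hence $0<\eta_{i+1}<10\,\delta_i<60\,\eta_i^2$, which gives \eqref{eq:eta} for $i+1$.

For the resulting tuple, $f_1,\dots,f_{r-1}$ are positive and $f_r=-\delta_r$ is negative. Thus $\ind G(\tau)=1$. Moreover, $\tau_r>1/\eta_r\ge60\cdot2^{2^r}$. Replacing $\tau_r$ by $\tau_r-2$ changes only the last pivot, which becomes $1/(\tau_r-2)-\eta_r\ge0$. This pivot is nonzero by Lemma~\ref{lem:inertia}, so the new matrix is positive definite.
\end{proof}

\section{When a Strand Has One Homology Group}
\label{sec:strands}

In this section, the numbers $\ind G_\sigma(\tau)$ are realized as homological degrees. Fix a smooth Weierstrass cubic $E$ over $\kk$ with origin $o$, and put $\cO(1):=\cO_E(3o)$. Its homogeneous coordinate ring
\[A:=\bigoplus_{a\in\ZZ}H^0(E,\cO(a))\]
is standard graded. For a finite set $J$ and $a\in\ZZ^J$, we write $\cO(a)$ for the external tensor product of the bundles $\cO(a_j)$ on $E^J$. An integral linear form $\lambda$ on $\ZZ^J$ defines a homomorphism $\lambda\colon E^J\to E$.

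We use the following results of Mumford \cite[\S16]{mum}. If $\cL$ is a line bundle on an abelian variety $X$ and $\varphi_\cL\colon X\to\widehat X$ is the associated homomorphism, then $\chi(\cL)^2=\deg\varphi_\cL$. If this number is nonzero, then $H^i(X,\cL)\ne0$ for exactly one $i$. For any ample line bundle $\mathcal M$, this $i$ is the number of positive roots, counted with multiplicity, of the polynomial $z\mapsto\chi(\cL\otimes\mathcal M^z)$.

\begin{lemma}
\label{lem:index}
Let $\lambda_1,\dots,\lambda_m$ be integral linear forms on $\ZZ^J$, and let $a_1,\dots,a_m$ be integers such that $q=\sum a_k\lambda_k^2$ is nondegenerate. Put $\cL=\bigotimes_k\lambda_k^*\cO(a_k)$. Then $H^i(E^J,\cL)\ne0$ if and only if $i=\ind(q)$.
\end{lemma}

\begin{proof}
We may assume that $\kk$ is algebraically closed. Let $Q$ be the matrix of $q$, and identify $E^J$ with its dual by the product principal polarization. Then $\varphi_\cL$ is given by the integer matrix $3Q$, so it has degree $\det(3Q)^2$. Applying this to the twists of $\cL$ gives an equality of polynomials
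\[\chi(\cL\otimes\cO(z,\dots,z))^2=\det(3Q+3z\,\mathrm{Id})^2.\]
The positive roots of $\chi(\cL\otimes\cO(z,\dots,z))$ therefore correspond, with multiplicity, to the negative eigenvalues of $Q$.
\end{proof}

Let $\mu\colon E^3\to E$ be the map $(x,y,y')\mapsto x+y-2y'$. We next represent the line bundles $\mu^*\cO(-b)$ by complexes. It is essential that the twists in these complexes do not depend on $b$.

\begin{lemma}
\label{lem:link}
There are integers $0=d_0<d_1<d_2<\cdots$ with the following property. For every $b\ge1$, there is a complex
\[\cC(b):=[\,\cC_0\longleftarrow\cC_1\longleftarrow\cC_2\longleftarrow\cdots], \qquad \cC_l=U_l\otimes_\kk\cO(-d_l,-d_l,-d_l),\]
on $E^3$ whose only nonzero homology sheaf is $\cH_1\cong\mu^*\cO(-b)$. Here the $U_l$ are finite-dimensional vector spaces depending on $b$, and $U_0\ne0$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the local ring of $E$ at $o$, with uniformizer $\pi$. Let $\Gamma\subset E^3\times\Spec\Lambda$ be the pullback of the graph of $\mu$. Up to an automorphism of $E^3$, the map $\mu$ is a projection, so $\Gamma$ is flat over $\Lambda$. Since $\cO(1,1,1)$ is ample on $E^3\times\Spec\Lambda$, the sheaf $\cO_\Gamma$ has a resolution $\cG_\bullet$ in which $\cG_0=\cO$ and each $\cG_l$ is a finite sum of copies of $\cO(-d_l,-d_l,-d_l)$, for some integers $0=d_0<d_1<\cdots$. We fix this resolution once and for all.

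Put $\Lambda_b:=\Lambda/(\pi^{3b})$. The sheaves $\cG_l$ and $\cO_\Gamma$ are flat over $\Lambda$, so $\cG_\bullet\otimes_\Lambda\Lambda_b$ resolves $\cO_\Gamma\otimes_\Lambda\Lambda_b$. Push this resolution forward along the finite map $E^3\times\Spec\Lambda_b\to E^3$. The result is a resolution of $\cO_Z$, where $Z$ is the divisor $\mu^*(3b\cdot o)$. Its $l$th term is again a finite sum of copies of $\cO(-d_l,-d_l,-d_l)$.

The zeroth term is $\Lambda_b\otimes_\kk\cO$, and its subsheaf $1\otimes\cO$ maps to $\cO_Z$ by the natural surjection. Let $\cC(b)$ be the quotient of the resolution by this subsheaf, so that $U_0=\Lambda_b/\kk\ne0$. The long exact sequence in homology gives $\cH_l=0$ for $l\ge2$ and an exact sequence
\[0\longrightarrow\cH_1\longrightarrow\cO\longrightarrow\cO_Z\longrightarrow\cH_0\longrightarrow0.\]
Thus $\cH_0=0$ and $\cH_1\cong\cO(-Z)\cong\mu^*\cO(-b)$.
\end{proof}

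Define the constant
\[h:=2d_{p+4}+1.\]
Let $B$ be the tensor product over $\kk$ of $2r+1$ copies of $A$, indexed by $x_1,\dots,x_r,y_0,\dots,y_r$, with its $\ZZ^{2r+1}$-grading. For $1\le i\le r$, let $\cC^i$ be the complex $\cC(hb_i)$ placed on the factors $(x_i,y_i,y_{i-1})$. Its differentials are matrices over $B$. They define a complex $C^i$ of graded free $B$-modules with terms
\[C^i_l=U^i_l\otimes_\kk B(-d_l\mathbf 1_i),\]
where $\mathbf 1_i\in\ZZ^{2r+1}$ is the indicator vector of $J_i$.

We will use only some of the graded strands of the tensor products of these complexes. For a vector
\[\alpha=(\varepsilon_1,\dots,\varepsilon_r;\ s_1,\dots,s_r;\ u_0,\dots,u_r)\in\NN^{3r+1},\]
let $\bar\alpha\in\NN^{2r+1}$ have $x_i$-coordinate $h(2s_i+\varepsilon_i)$ and $y_j$-coordinate $501\,hu_j$. Call $\alpha$ \textbf{admissible} if every $\varepsilon_i$ and every $u_j$ is $0$ or $1$. For admissible $\alpha$, define a complex of vector spaces
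\[K(\alpha):=\Big(\bigotimes_{i\,:\,\varepsilon_i=1}C^i\Big)_{\bar\alpha},\]
where the tensor product is over $B$ and the empty product is $B$. Finally, put
\[\sigma(\alpha):=\{i\mid\varepsilon_i=u_{i-1}=u_i=1\}, \qquad \nu(\alpha):=\ind G_{\sigma(\alpha)}(2s_1+1,\dots,2s_r+1).\]

\begin{proposition}
\label{prop:strand}
Let $\alpha$ be admissible and let $0\le l\le p$. Then $H_l(K(\alpha))\ne0$ if and only if $l=\nu(\alpha)$.
\end{proposition}

\begin{proof}
Write $\sigma=\sigma(\alpha)$, $J=J_\sigma$, and $\tau_i=2s_i+1$. Suppose $\varepsilon_i=1$ but $i\notin\sigma$. Then $\bar\alpha$ vanishes at some coordinate of $J_i$, so the terms $C^i_m$ with $m>0$ contribute nothing in degree $\bar\alpha$. We may therefore replace such a factor $C^i$ by $U^i_0\otimes_\kk B$. The K\"unneth formula now gives
\[K(\alpha)\cong V\otimes_\kk H^0(E^J,\cK_\bullet), \qquad\text{where}\quad \cK_\bullet:=\cO(\bar\alpha|_J)\otimes\bigotimes_{i\in\sigma}\cC^i.\]
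Here $H^0$ is applied term by term, and $V$ is a tensor product of spaces $U^i_0$ and spaces $A_{\bar\alpha_j}$ with $j\notin J$. In particular, $V\ne0$.

By Lemma~\ref{lem:link}, the complex of vector bundles $\cK_\bullet$ is quasi-isomorphic to a line bundle $\cL$ placed in homological degree $|\sigma|$. The quadratic form of $\cL$ is $h\,q_\sigma(\tau)$. The hypercohomology of $\cK_\bullet$ in homological degree $l$ is thus $H^{|\sigma|-l}(E^J,\cL)$. By Lemmas~\ref{lem:inertia} and~\ref{lem:index}, this group is nonzero exactly when $l=\nu(\alpha)$.

It remains to compare the hypercohomology with the homology of $H^0(E^J,\cK_\bullet)$. The hypercohomology spectral sequence has finitely many rows, and its term $H^a(E^J,\cK_m)$ lies in homological degree $m-a$. We claim that
\begin{equation}
\label{eq:rows}
a>0\ \text{ and }\ H^a(E^J,\cK_m)\ne0 \quad\Longrightarrow\quad m-a\ge p+2.
\end{equation}
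Indeed, $\cK_m$ is a sum of line bundles $\cO(\bar\alpha|_J-\sum_{i\in\sigma}d_{m_i}\mathbf 1_i)$ with $\sum m_i=m$. Choose one with nonzero $H^a$, and let $k$ be the number of indices $i$ with $m_i\ge p+5$. Every $j\in J$ lies in at most two triples and satisfies $\bar\alpha_j\ge h>2d_{p+4}$. Hence the line bundle has positive degree on the factor $j$, unless $j$ lies in one of those $k$ triples. At most $3k$ factors can therefore carry an $H^1$, so $0<a\le3k$. It follows that $m-a\ge(p+5)k-3k\ge p+2$.

By \eqref{eq:rows}, only the row $a=0$ is present in homological degrees at most $p+1$. Its homology therefore agrees with the hypercohomology in degrees at most $p$.
\end{proof}

\section{Delaying the Large Syzygy}
\label{sec:delay}

We now assemble the $p$th tensor powers of the strands $K(\alpha)$ into one complex and prove Theorem~\ref{thm:sharp}. This complex is not a resolution, but it has no homology strictly between degrees $0$ and $p$. The following standard argument shows what such a complex says about syzygies.

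\begin{lemma}
\label{lem:gap}
Let $F_\bullet=[F_0\leftarrow F_1\leftarrow\cdots]$ be a complex of finitely generated graded $S$-modules with $H_l(F_\bullet)=0$ for $0<l<p$. Put $M=H_0(F_\bullet)$ and $a_i=\max\{t_{i-l}(F_l)\mid0\le l\le i\}$.
\begin{enumerate}
\item[(a)] For $i\le p$, we have $t_i(M)\le a_i$.
\item[(b)] If $t_0(H_p(F_\bullet))>a_p$, then $t_{p+1}(M)\ge t_0(H_p(F_\bullet))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F'_\bullet$ be the kernel of $F_\bullet\to M$. It has no homology below degree $p$, and $H_p(F'_\bullet)=H_p(F_\bullet)$. Its hyper-Tor groups therefore satisfy $\Tor_i(F'_\bullet,\kk)=0$ for $i<p$ and $\Tor_p(F'_\bullet,\kk)=H_p(F_\bullet)\otimes_S\kk$. The group $\Tor_i(F_\bullet,\kk)$ is filtered by subquotients of the groups $\Tor_{i-l}(F_l,\kk)$, so it vanishes in degrees above $a_i$. Both statements now follow from the exact sequence
\[\Tor_i(F_\bullet,\kk)\longrightarrow\Tor_i(M,\kk)\longrightarrow\Tor_{i-1}(F'_\bullet,\kk)\longrightarrow\Tor_{i-1}(F_\bullet,\kk).\qedhere\]
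\end{proof}

To define our complex, place $B$ in homological degree $0$ and form $B\oplus C^i$. Its zeroth term $B\oplus C^i_0$ is a commutative ring in which $C^i_0$ is an ideal of square zero. Letting $C^i_0$ act as zero on $C^i$ makes $B\oplus C^i$ a complex of modules over this ring. Hence
\[C:=(B\oplus C^1)\otimes_B\cdots\otimes_B(B\oplus C^r)\]
is a complex of modules over its zeroth term. It is graded by $\ZZ^r\times\ZZ^{2r+1}$, where the $i$th coordinate is $0$ on the summand $B$ of the $i$th factor and $1$ on the summand $C^i$.

The map $\alpha\mapsto(\varepsilon,\bar\alpha)$ is additive. Therefore
\[\bigoplus_{\alpha\in\NN^{3r+1}}\big(C_{(\varepsilon,\bar\alpha)}\big)^{\otimes p},\]
with tensor powers over $\kk$ and factorwise multiplication, is again a complex of modules over its zeroth term. If $\alpha$ is not admissible, then neither is any $\alpha'\ge\alpha$, so the nonadmissible components form a subcomplex of submodules. The quotient by this subcomplex is
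\[F_\bullet:=\bigoplus_{\alpha\ \mathrm{admissible}}K(\alpha)^{\otimes p}.\]
It is a complex of $\NN^{3r+1}$-graded modules over the commutative ring $F_0$. We also give it a $\ZZ$-grading by the sum of the coordinates of $\alpha$.

\begin{lemma}
\label{lem:terms}
There is a constant $c$ such that, for every $r$, the ring $F_0$ is a quotient of a standard graded polynomial ring $S$ in at most $cr$ variables. Each $F_l$ is a finitely generated $S$-module, and $t_i(F_l)\le c$ whenever $i+l\le p$.
\end{lemma}

\begin{proof}
Divide the coordinates of $\alpha$ into $2r+1$ blocks, namely the pairs $(\varepsilon_i,s_i)$ and the single coordinates $u_j$. Define vector spaces
\begin{align*}
X^i_l(1,s)&:=U^i_l\otimes A_{h(2s+1)-d_l}, & X^i_0(0,s)&:=A_{2hs},\\
Y_{l,l'}(u)&:=A_{501hu-d_l-d_{l'}}, & X^i_l(0,s)&:=0\quad\text{for } l>0.
\end{align*}
For admissible $\alpha$, and with the convention $l_0=l_{r+1}=0$, the definition of $K(\alpha)$ gives
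\begin{equation}
\label{eq:blocks}
K(\alpha)_l=\bigoplus_{l_1+\cdots+l_r=l}\ \bigotimes_{i=1}^rX^i_{l_i}(\varepsilon_i,s_i)\otimes\bigotimes_{j=0}^rY_{l_j,l_{j+1}}(u_j).
\end{equation}
Multiplication preserves each summand and acts on it block by block.

Taking $l=0$ shows that $F_0$ is the tensor product of the $2r+1$ block algebras
\[\bigoplus_{\varepsilon\in\{0,1\},\ s\ge0}X^i_0(\varepsilon,s)^{\otimes p} \qquad\text{and}\qquad \bigoplus_{u\in\{0,1\}}Y_{0,0}(u)^{\otimes p}.\]
These are standard graded by $\varepsilon+s$ and by $u$, because $A$ is standard graded. Since $b_2=\cdots=b_r$, they belong to a list of three algebras that does not depend on $r$. Present each one as a quotient of the symmetric algebra on its degree one part, and let $S$ be the tensor product of these polynomial rings. The number of variables of $S$ is at most a constant times $r$.

By \eqref{eq:blocks}, the module $F_l$ is a finite direct sum indexed by the $p\times r$ arrays $(l_{k,i})$ of nonnegative integers with total sum $l$. Each summand is a tensor product over $\kk$ of $2r+1$ block modules, of the forms
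\[\bigoplus_{\varepsilon,s}\ \bigotimes_{k=1}^pX^i_{l_{k,i}}(\varepsilon,s) \qquad\text{and}\qquad \bigoplus_{u}\ \bigotimes_{k=1}^pY_{l_{k,j},\,l_{k,j+1}}(u).\]
These are finitely generated over the corresponding block algebras, again because $A$ is standard graded. At most $l$ columns of the array are nonzero, and each column affects three blocks. Hence all but at most $3l$ of the block modules are the block algebras themselves.

For $l\le p$, the block modules belong to a finite list that does not depend on $r$. Choose a constant $\beta$ that bounds all degrees in their minimal free resolutions over the block polynomial rings. The minimal $S$-free resolution of a summand of $F_l$ is the tensor product of these resolutions. Consider a basis element in its $i$th term. At most $i$ of its factors have positive homological degree. Among the other factors, at most $3l$ have positive internal degree, since a block algebra is generated in degree zero. Thus $t_i(F_l)\le(i+3l)\beta\le3p\beta$ when $i+l\le p$.
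\end{proof}

\begin{lemma}
\label{lem:homology}
We have $H_l(F_\bullet)=0$ for $0<l<p$, and $t_0(H_p(F_\bullet))\ge2^{2^r}$.
\end{lemma}

\begin{proof}
Let $\alpha$ be admissible. By the K\"unneth formula and Proposition~\ref{prop:strand}, the only possible homology of $K(\alpha)^{\otimes p}$ in degrees at most $p$ is $H_{\nu(\alpha)}(K(\alpha))^{\otimes p}$, which lies in degree $p\,\nu(\alpha)$. This proves the first statement. It also shows that
\[H_p(F_\bullet)_\alpha\ne0\quad\Longleftrightarrow\quad\nu(\alpha)=1.\]

Take $\tau$ from Proposition~\ref{prop:greedy}. Let $\alpha^*$ have every $\varepsilon_i$ and $u_j$ equal to $1$, and $s_i^*=(\tau_i-1)/2$. Then $\nu(\alpha^*)=1$, so the multigraded module $H_p(F_\bullet)$ is nonzero in degree $\alpha^*$. It therefore has a minimal generator in some degree $\alpha\le\alpha^*$, and this degree satisfies $\nu(\alpha)=1$.

Suppose that $s_r<s_r^*$. Then $G_{\sigma(\alpha)}(2s_1+1,\dots,2s_r+1)$ is obtained from a principal submatrix of $G(\tau_1,\dots,\tau_{r-1},\tau_r-2)$ by adding a nonnegative diagonal matrix. It is positive definite, which contradicts $\nu(\alpha)=1$. Hence $s_r=s_r^*$, and the generator has total degree at least $s_r^*\ge2^{2^r}$.
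\end{proof}

\begin{proposition}
\label{prop:core}
There is a constant $c$ such that, for all large $r$, some standard graded polynomial ring $S$ in at most $cr$ variables contains an ideal $I$ with
\[t_i(S/I)\le c\quad\text{for } i\le p, \qquad t_{p+1}(S/I)\ge2^{2^r}.\]
\end{proposition}

\begin{proof}
Take $c$ and $S$ from Lemma~\ref{lem:terms}. The module $H_0(F_\bullet)$ is a quotient of $F_0$, so it has the form $S/I$. In the notation of Lemma~\ref{lem:gap}, we have $a_i\le c$ for $i\le p$. As soon as $2^{2^r}>c$, Lemmas~\ref{lem:gap} and~\ref{lem:homology} give both inequalities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $c$ and $I$ from Proposition~\ref{prop:core}, with $r=\lfloor n/c\rfloor$, and fix an integer $d\ge c$. We show that the truncation $I_{\ge d}$ has the required properties. The module $M=I/I_{\ge d}$ vanishes in degrees at least $d$, so the Koszul complex gives $t_i(M)\le d+i-1$. For $i\le p-1$, the long exact sequence of Tor yields
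\[t_i(I_{\ge d})\le\max\{t_i(I),\,t_{i+1}(M)\}\le d+i.\]
Since $I_{\ge d}$ vanishes in degrees below $d$, it has property $N_{d,p}$. The same sequence gives
\[2^{2^r}\le t_p(I)\le\max\{t_p(I_{\ge d}),\,d+p-1\}.\]
Thus $t_{p+1}(S/I_{\ge d})\ge2^{2^r}$ for large $n$. Adjoining unused variables brings the number of variables to exactly $n$ and does not change the graded Betti numbers. Since $r\ge n/(2c)$ for large $n$, the theorem follows.
\end{proof}

\section{Prime Ideals and Veronese Subrings}
\label{sec:primes}

Two more operations lead from Proposition~\ref{prop:core} to Theorem~\ref{mainthm}. The first produces a domain, at the cost of one step of the resolution. It consists of the Rees-like algebra and the step-by-step homogenization of McCullough and Peeva \cite{mp}. They determine the entire resolution; we include a short proof of the estimates we need, valid over any field.

\begin{lemma}
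\label{lem:prime}
Let $S$ have $n$ variables, and let $I\subset S$ be minimally generated by forms $f_1,\dots,f_m$ of positive degree. Suppose that $t_i(S/I)\le c$ for $i\le p+1$ and that $t_{p+2}(S/I)\ge(p+3)(c+1)$. Then there is a graded domain $R$, a quotient of a standard graded polynomial ring in $n+2m+2$ variables, with
\[t_i(R)\le(p+1)(c+1)\quad\text{for } i\le p, \qquad t_{p+1}(R)\ge t_{p+2}(S/I).\]
\end{lemma}

\begin{proof}
Let $\xi$ be a variable of degree one, and consider the domain $\cR:=S[I\xi,\xi^2]\subset S[\xi]$. As a module over the polynomial ring $P:=S[\xi^2]$, it equals $P\oplus IP\xi$. Hence
\[\Tor_b^P(\cR,\kk)=\Tor_b^P(P,\kk)\oplus\Tor_{b+1}^S(S/I,\kk)(-1).\]
The ring $\cR$ is a quotient of $T:=P[Y_1,\dots,Y_m]$, where $Y_j$ maps to $f_j\xi$ and has degree $\deg f_j+1\le c+1$. Let $V$ be the span of the $Y_j$. Viewing the Koszul complex on the variables of $T$ as a double complex gives a spectral sequence
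\[E^1_{a,b}={\textstyle\bigwedge^a}V\otimes\Tor_b^P(\cR,\kk)\ \Longrightarrow\ \Tor_{a+b}^T(\cR,\kk).\]
For $b\le p$, the term $E^1_{a,b}$ vanishes in degrees above $(a+1)(c+1)$. Thus $t_i(\cR)\le(p+1)(c+1)$ over $T$ for $i\le p$.

The term $E^1_{0,p+1}$ is nonzero in degree $t_{p+2}(S/I)+1$. Multiplication by $Y_j$ carries $IP\xi$ into the free summand $P$, so it acts as zero on $\Tor_{p+1}^P(\cR,\kk)$. Hence the first differential into $E^1_{0,p+1}$ vanishes. The later differentials into this position start at positions $(a,p+2-a)$ with $2\le a\le p+2$, which vanish in degrees above $(p+3)(c+1)$. It follows that $t_{p+1}(\cR)\ge t_{p+2}(S/I)+1$ over $T$.

It remains to make the grading standard. Let $Y$ be one of the $m+1$ variables $Y_1,\dots,Y_m,\xi^2$ of $T$. It has some degree $e\ge2$, and its image $y\in\cR$ is nonzero. Substitute $Y=Y'v^{e-1}$, where $Y'$ and $v$ are new variables of degree one. The map $\kk[Y]\to\kk[Y',v]$ is graded and flat, so this base change preserves graded Betti numbers. The new quotient ring is
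\[\cR':=\cR[Y',v]/(f), \qquad f:=Y'v^{e-1}-y.\]
If $vg=fg'$ in $\cR[Y',v]$, then reduction modulo $v$ shows that $v$ divides $g'$, and so $f$ divides $g$. Thus $v$ is a nonzerodivisor on $\cR'$. Since $\cR'[v^{-1}]=\cR[v,v^{-1}]$, the ring $\cR'$ is a domain containing $\cR$. Repeating this step for each of the $m+1$ variables produces $R$.
\end{proof}

The second operation is the passage to a Veronese subring. For a graded module $M$, write $M^{(d)}:=\bigoplus_jM_{jd}$. We use the following vanishing theorem of Green \cite[Theorem~2.2]{green}, proved over every field by Bruns, Conca, and R\"omer \cite[Corollary~3.7]{bcr}. If $W$ is a standard graded polynomial ring, then its Koszul homology with respect to a basis of $W_d$ satisfies
\begin{equation}
\label{eq:green}
H_i(W_d;W)_e=0\qquad\text{for } e\ge id+i+d.
\end{equation}
That high Veronese subrings have property $N_p$ is well known; see \cite{bcr}. We also need the large syzygy to survive, and an extra variable ensures this.

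\begin{lemma}
\label{lem:veronese}
Let $R=S/I$, and let $c$ be a positive integer with $t_i(R)\le c$ for $i\le p$. Put $d=c+p$, and suppose $t_{p+1}(R)>(p+2)d$. Let $R':=R[z]^{(d)}$, where $z$ is a variable of degree one. Then the defining ideal of $R'$ in $\Sym(R'_1)$ has property $N_p$, and $t_{p+1}(R')\ge t_{p+1}(R)/d$.
\end{lemma}

\begin{proof}
Put $W:=S[z]$. We first work over $P:=\Sym(W_d)$. Let $L_\bullet=[L_0\leftarrow\cdots\leftarrow L_p]$ be the beginning of the minimal free resolution of $R$ over $S$. Let $Z:=H_p(L_\bullet)$, so that $t_0(Z)=t_{p+1}(R)$. The complex of $P$-modules $L_\bullet[z]^{(d)}$ has homology $R'$ in degree $0$, homology $Z[z]^{(d)}$ in degree $p$, and no other homology.

The terms of this complex are sums of modules $W(-u)^{(d)}$ with $0\le u\le c$, and
\[\Tor_i^P\big(W(-u)^{(d)},\kk\big)_j=H_i(W_d;W)_{jd-u}.\]
If $i\le p$ and $j\ge i+2$, then $jd-u\ge id+d+p$, so this group vanishes by \eqref{eq:green}. In the notation of Lemma~\ref{lem:gap}, we therefore have $a_i\le i+1$ for $i\le p$. Hence $t_i(R')\le i+1$ over $P$ for $i\le p$.

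Setting $z=1$ defines a surjection $Z[z]^{(d)}\to Z$ compatible with the ring map $W^{(d)}\to S$. If $Z[z]^{(d)}$ is generated in degrees at most $j$, it follows that $Z$ is generated in degrees at most $jd$. Thus
\[t_0\big(Z[z]^{(d)}\big)\ge t_{p+1}(R)/d>p+2,\]
and Lemma~\ref{lem:gap}(b) gives $t_{p+1}(R')\ge t_{p+1}(R)/d$ over $P$.

Finally, let $V$ be the kernel of $W_d\to R'_1$, placed in degree one. The Koszul complex gives
\[\Tor_i^P(R',\kk)\cong\bigoplus_a{\textstyle\bigwedge^a}V\otimes\Tor_{i-a}^{\Sym(R'_1)}(R',\kk).\]
The bounds $t_i(R')\le i+1$ for $i\le p$ therefore hold over $\Sym(R'_1)$. There the defining ideal contains no linear forms, so it has property $N_p$. For $i=p+1$, the summands with $a>0$ vanish in degrees above $p+2$. Hence the lower bound on $t_{p+1}(R')$ also holds over $\Sym(R'_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Apply Proposition~\ref{prop:core} with $p+1$ in place of $p$. There is a constant $c_1$, which we may take to be an integer, such that for all large $r$ we have an ideal $I$ in at most $c_1r$ variables with
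\[t_i(S/I)\le c_1\quad\text{for } i\le p+1, \qquad t_{p+2}(S/I)\ge2^{2^r}.\]
This ideal has at most $(c_1r+1)^{c_1}$ minimal generators. For large $r$, Lemma~\ref{lem:prime} gives a standard graded domain $R$, in a number of variables bounded by a polynomial in $r$, with
\[t_i(R)\le c_2:=(p+1)(c_1+1)\quad\text{for } i\le p, \qquad t_{p+1}(R)\ge2^{2^r}.\]

Now apply Lemma~\ref{lem:veronese} with $d=c_2+p$. The ring $R'=R[z]^{(d)}$ is a domain, so its defining ideal is prime. This ideal has property $N_p$, and $t_{p+1}(R')\ge2^{2^r}/d$. Because $d$ is a constant, there is a constant $c_3$ with $\dim_\kk R'_1\le r^{c_3}$ for all large $r$.

Given a large $n$, take $r=\lfloor n^{1/c_3}\rfloor$ and adjoin unused variables until there are exactly $n$. This preserves primality and graded Betti numbers. With $c=1/(2c_3)$, we have $2^{2^r}/d\ge2^{2^{n^c}}$ for all large $n$, which completes the proof.
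\end{proof}

\end{document}
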